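\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}\newcommand{\A}{\mathbb{A}}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}\newcommand{\cR}{\mathcal{R}}
\newcommand{\orho}{\overline{\rho}}\newcommand{\til}{\tilde}
\newcommand{\sm}{\setminus}\newcommand{\bd}{\partial}
\newcommand{\too}[1]{\xrightarrow{#1}}
\DeclareMathOperator{\pr}{pr}\DeclareMathOperator{\inter}{int}
\DeclareMathOperator{\supp}{supp}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\newtheorem{theoremain}{Theorem}
\renewcommand{\thetheoremain}{\Alph{theoremain}}
\newtheorem{corollarymain}[theoremain]{Corollary}
\numberwithin{equation}{section}

\title[Realizing rotation numbers by minimal sets]{Every rotation number on an invariant continuum is realized by a minimal set}
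\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $K$ be any invariant continuum of a homeomorphism of the closed annulus isotopic to the identity. We prove that the rotation set in $K$ is closed and that each of its elements is realized by a minimal subset of $K$. Thus the discrete exceptional set allowed by the theorems of Handel (for the whole annulus) and Koropecki (for annular continua) is always empty. We also prove that if $K$ is a circloid, then orbits in $\bd K$ follow, with bounded error, any sequence of speeds taken from a compact subinterval of the interior of the rotation set. In particular a circloid with two rotation numbers carries positive topological entropy. No regularity, area-preserving or attracting hypothesis is made.
\end{abstract}
\maketitle

Orbits of an annulus homeomorphism may turn at different speeds, and a basic problem of rotation theory is to find, for each speed that occurs, a compact invariant set which turns at that speed. For area-preserving twist maps the Aubry--Mather sets do this. This paper deals with arbitrary homeomorphisms.

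Throughout, $f$ is a homeomorphism of $\A=\T^1\times[0,1]$ isotopic to the identity, $\pi\colon\cA=\R\times[0,1]\to\A$ is the universal covering, $T(x,y)=(x+1,y)$, and $F$ is a lift of $f$. For $z\in\A$ and $n\in\Z$ put $\Delta^F_n(z)=\pr_1(F^n(\til z)-\til z)$, where $\pi(\til z)=z$. The \emph{rotation number} of $z$ is $\lim_{n\to\infty}\Delta^F_n(z)/n$, when the limit exists. The \emph{rotation set} $\rho(F,X)$ of a compact invariant set $X$ consists of the rotation numbers of its points, and the \emph{rotation interval} $\orho(F,X)$ is its convex hull. We say that $X$ \emph{realizes} $\alpha$ if $\orho(F,X)=\{\alpha\}$. In that case $\Delta_n^F/n\to\alpha$ uniformly on $X$.

Handel \cite{H90} proved that $\rho(F,\A)$ is closed and that, outside a discrete set, its elements are realized by compact invariant sets. Koropecki \cite{K} extended this to invariant essential annular continua. Both papers leave open whether exceptional values exist. They were ruled out by Le Calvez for area-preserving diffeomorphisms \cite{L04}, and by Conejeros and Tal for area-preserving homeomorphisms and for Mather regions of instability \cite{CT}; the latter paper records the general question as open. For $C^{1+\epsilon}$ Birkhoff regions of instability, Addas-Zanata and Tal showed that there are at most two exceptional values \cite{AT}. Our first result settles the question, and also removes the hypothesis that the continuum is annular.

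\begin{theoremain}\label{A}
Let $K\subset\A$ be any $f$-invariant continuum, for instance $K=\A$. Then $\rho(F,K)$ is closed, and every $\alpha\in\rho(F,K)$ is realized by a minimal set contained in $K$.
\end{theoremain}

Connectedness cannot be dropped, since a rotational horseshoe contains minimal Cantor sets with more than one rotation number. Nor can one require $\Delta_n^F-n\alpha$ to be bounded on the realizing set: by the Gottschalk--Hedlund theorem this fails for the minimal pseudo-circle of \cite{H82}, which has no circle rotation as a factor.

Theorem \ref{A} comes from a dichotomy. Say that a compact interval $J$ of positive length is \emph{shadowed in $K$} (for $F$) if there is $C>0$ such that, for every finite sequence of reals $x_0,\dots,x_n$ with $x_{i+1}-x_i\in J$, some $z\in\pi^{-1}(K)$ satisfies
\[
|\pr_1F^i(z)-x_i|\le C\qquad(0\le i\le n).
\]
By compactness the same then holds for bi-infinite sequences. Taking $x_i=i\alpha$, we see that each $\alpha\in J$ is realized by a compact invariant subset of $K$ on which $|\Delta_n^F-n\alpha|\le 2C$.

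\begin{theoremain}\label{B}
Let $K$ be an $f$-invariant continuum, $Y\subset K$ a compact invariant set such that $f|_Y$ is chain transitive, and $\alpha\in\orho(F,Y)$. Then $\alpha$ is realized by a compact invariant subset of $Y$, or $\alpha$ is interior to an interval which is shadowed in $K$.
\end{theoremain}

An \emph{essential annular continuum} is a continuum in $\inter\A$ whose complement has exactly two components, one containing each boundary circle. A \emph{circloid} is one which properly contains no other. The rotation set of an invariant circloid is a closed interval \cite[Corollary C]{K}, and we show that any compact part of its interior is shadowed.

\begin{theoremain}\label{C}
If $K$ is an $f$-invariant circloid, then every nondegenerate compact interval contained in the interior of $\rho(F,K)$ is shadowed in $\bd K$.
\end{theoremain}

\begin{corollarymain}\label{D}
If the rotation set of an invariant circloid $K$ has more than one point, then $f|_{\bd K}$ has positive topological entropy.
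\end{corollarymain}

This answers the Question in the introduction of \cite{K}. Positive entropy was obtained for attracting circloids by Passeggi, Potrie and Sambarino \cite{PPS}, and for dissipative maps or locally stable circloids by Le Calvez and Tal \cite{LT22}, who ask whether these hypotheses are needed. Finitary criteria for rotational chaos are given in \cite{PT,PP}. The abstract of an earlier version of \cite{PT} announced a proof of a folklore conjecture on entropy and rotation sets, apparently this one; the current version describes the conjecture without that announcement. We do not use that work. We do not know whether the endpoints of $\rho(F,K)$ can be allowed in Theorem \ref{C}.

Our main tool is the forcing theory of Le Calvez and Tal \cite{LT18,LT22}, and Nielsen--Thurston theory is not needed. The horseshoe of Section \ref{s:bridges} is a version of theirs, formulated with crossing continua in the spirit of \cite{KY}, and the distinction between visiting and crossing a transverse loop is also theirs. The use of Hausdorff limits of chain transitive sets goes back to \cite{H90}. The modification of the map outside $K$ comes from \cite{FL,K}, and the combination of Baire's theorem with long subcontinua from \cite{BG,K}. To these we add the passage to a smallest chain transitive set having $\alpha$ in its rotation interval, a speed estimate for horseshoes forced by pseudo-orbits, and Lemma \ref{l:ring}, which ties the long subcontinua of a circloid to a horseshoe.

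\section{Half-planes and long continua}

\subsection{Cyclic order}
A \emph{half-plane} in an oriented plane $P$ is the closure of a complementary component of a properly embedded line. An oriented line $\phi$ bounds the half-planes $R(\phi)$ on its right and $L(\phi)$ on its left. By the Schoenflies theorem, finitely many pairwise disjoint half-planes can be straightened to disjoint circular segments of a disk, so they have a cyclic order. It is preserved by orientation-preserving homeomorphisms, by passing to a subfamily, and by replacing a member with a half-plane contained in it.

The pairs $(H_1,H_3)$ and $(H_2,H_4)$ are \emph{linked} if the four half-planes are pairwise disjoint and their cyclic order is $H_1,H_2,H_3,H_4$ or the reverse. In that case every closed connected set containing $H_1\cup H_3$ meets every closed connected set containing $H_2\cup H_4$.

Let $S$ be an orientation-preserving homeomorphism of $P$. An oriented line $\phi$ with $L(S\phi)\subset\inter L(\phi)$ is an \emph{axis} for $S$. A half-plane $H$ is \emph{lateral} if it is disjoint from $R(S^{-k}\phi)\cup L(S^k\phi)$ for large $k$. The cyclic order of the triple $R(S^{-k}\phi),H,L(S^k\phi)$ does not depend on $k$, and assigns to $H$ one of two \emph{sides}. Disjoint lateral half-planes on one side are linearly ordered, from $R(S^{-k}\phi)$ towards $L(S^k\phi)$. The map $S$ preserves sides and order, and $H<H'$ whenever $H\subset R(S^i\phi)$ and $H'\subset L(S^i\phi)$ for some $i$.

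Suppose that $A$ and $B$ are lateral, on the same side, and that all their $S$-translates are pairwise disjoint. Then there is a unique translate $B_0$ of $B$ such that, writing $A_k=S^kA$ and $B_k=S^kB_0$,
\begin{equation}\label{e:order}
\dots<A_k<B_k<A_{k+1}<B_{k+1}<\cdots.
\end{equation}

\subsection{Subcontinua of circloids}
The \emph{width} of a continuum $E\subset\cA$ is the length of $\pr_1(E)$. By boundary bumping, every compact subinterval of $\pr_1(E)$ is the projection of a subcontinuum of $E$. The boundary of a circloid is a continuum separating the boundary circles of $\A$ \cite[\S1]{K}.

\begin{lemma}\label{l:long}
Let $X$ be the boundary of a circloid and $\cX=\pi^{-1}(X)$.
\begin{enumerate}
\item For every open set $O$ meeting $X$ there is $L$ such that each subcontinuum of $\cX$ of width at least $L$ meets $\pi^{-1}(O)$.
\item Every point of $\cX$ lies in subcontinua of $\cX$ of arbitrarily large width.
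\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) is contained in \cite[Lemma 1.1]{K}. Since $\cX$ separates the boundary lines of $\cA$, it has subcontinua of arbitrarily large width, and by (1) their translates come arbitrarily close to a given $z\in\cX$. Given $L$, boundary bumping yields subcontinua of width between $L$ and $2L$ which come arbitrarily close to $z$. A Hausdorff limit of these contains $z$ and has width at least $L$.
\end{proof}

\section{Dynamical setting and earlier results}

\subsection{Rotation intervals and chains}
The following facts are standard; see \cite[\S2]{K}. The interval $\orho(F,X)$ is the set of numbers $\rho(F,\mu)=\int\Delta_1^F\,d\mu$, for invariant probabilities $\mu$ on $X$, and its endpoints are attained by ergodic measures. The accumulation points of $\Delta_n^F(z)/n$ lie in $\orho(F,\omega(z))$.

We call a compact invariant set \emph{chain transitive} if the restriction of the map to it is. Limit sets of orbits, supports of ergodic measures, and Hausdorff limits of chain transitive sets are chain transitive. If $X_k\to X$ in the Hausdorff topology, $\alpha_k\in\orho(F,X_k)$ and $\alpha_k\to\alpha$, then $\alpha\in\orho(F,X)$.

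\begin{theorem}[Franks \cite{F}; see also {\cite[Theorem 2.7]{K}}]\label{t:franks}
If $0\in\orho(F,X)$ for some chain transitive set $X\subset\A$, then $F$ has a fixed point.
\end{theorem}

\subsection{Localizing in a continuum}\label{s:setup}
Let $K\subset\inter\A$ be an invariant continuum separating the boundary circles. Let $U_\pm$ be the components of $\A\sm K$ containing these circles. The other components are open disks, and $\hat K=\A\sm(U_+\cup U_-)$ is an essential annular continuum. A recurrent point in one of these disks can only have a rational rotation number, because the disk is periodic and the point returns to a compact part of it.

Adding a circle of prime ends turns $U_\pm$ into a closed annulus, to which $f$ and $F$ extend. The rotation numbers $\rho^\pm$ on the two added circles are the \emph{prime ends rotation numbers}. Call a rational $r=p/q$, with $q\geq 1$, \emph{regular} if $r\ne\rho^\pm$. For regular $r$, \cite[Proposition 3.2]{K}, which follows from \cite[Lemma 5.1]{FL}, provides a homeomorphism $g$ of $\A$ isotopic to the identity and a lift $G$ such that
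\begin{itemize}
\item $G=T^{-p}F^q$ in a neighborhood of $\pi^{-1}(\hat K)$;
\item $G$ has no fixed point outside $\pi^{-1}(\hat K)$.
\end{itemize}
We fix $K,r,g,G$ until the end of Section \ref{s:combs}. On $K$, rotation number $s$ for $F$ corresponds to rotation number $q(s-r)$ for $G$. If $J$ is shadowed in $K$ for $G$, then $r+J/q$ is shadowed in $K$ for $F$.

\begin{lemma}\label{l:local}
There is $\theta_0>0$ with the following properties.
\begin{enumerate}
\item Let $\Lambda\neq\emptyset$ be compact and invariant by a power of $g$. If all its points have the same irrational rotation number $\theta\in(0,\theta_0)$ for $G$, then $\Lambda\cap K\ne\emptyset$.
\item If $J$ is shadowed in $\A$ for $G$ and $\inter J$ meets $(0,\theta_0)$, then $J$ is shadowed in $K$ for $G$.
\end{enumerate}
\end{lemma}
\begin{proof}
On the prime ends compactification of $U_\pm$, the extension of $G$ has no fixed point, since $r$ is regular. By Theorem \ref{t:franks} and a Hausdorff limit argument, there is $\theta_0>0$ such that no minimal set of $g$ in $U_\pm$ realizes a number in $(0,\theta_0)$. If the set $\Lambda$ in (1) were disjoint from $K$, its $g$-orbit would contain a minimal set disjoint from $K$ and realizing $\theta$. Such a set meets neither the complementary disks nor $U_\pm$, which is absurd.

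For (2), let $C$ be the shadowing constant and choose an irrational $\theta$ in $\inter J\cap(0,\theta_0)$. A finite sequence with increments in $J$ extends to a bi-infinite one with increments in $J$ and $x_{i+N}=x_i+N\theta$, for some large $N$. Let $\Lambda$ be the projection to $\A$ of the set of $z\in\cA$ for which there is $t\in[0,1]$ with $|\pr_1G^i(z)-x_i-t|\le C$ for all $i\in\Z$. It is nonempty, compact and $g^N$-invariant, and its points have rotation number $\theta$. By (1) it meets $K$, which gives shadowing in $K$ with constant $C+1$.
\end{proof}

\subsection{Transverse foliations}
The existence of maximal isotopies \cite{BCL} and Le Calvez's foliation theorem \cite{L05} give the following. There is a closed set $\Sigma\subset\inter\A$, whose lifts are fixed by $G$, and an oriented foliation of $\inter\A\sm\Sigma$. Every component $M$ of $\inter\A\sm\Sigma$ is $g$-invariant. Let $P$ be its universal cover, with the lifted foliation, and let $\varpi\colon P\to\cA$ be a lift of the covering $P\to M$. Then $g|_M$ has a lift $h$ commuting with the deck transformations, such that $\varpi h=G\varpi$ and
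\[
x\prec h(x)\qquad\text{for all }x\in P.
\]
Here $x\prec y$ means that $x$ is joined to $y$ by a nonconstant \emph{transverse} path, that is, one which locally crosses leaves from right to left. The relation $\prec$ is open, transitive and invariant by deck transformations. Concatenating such paths along an orbit gives its \emph{trajectory}. For a deck transformation $S$, define $\kappa(S)\in\Z$ by $\varpi S=T^{\kappa(S)}\varpi$.

Leaves in $P$ are lines, and a transverse path meets each at most once. We write $R(x)$ and $L(x)$ for the half-planes bounded by the leaf through $x$, and call them a \emph{source} and a \emph{sink} respectively. For a source $A$ and a sink $B$,
\[
h^{-1}(A)\subset\inter A,\qquad h(B)\subset\inter B.
\]
A family of pairwise disjoint sources is locally finite, since a flow box meets at most one of them. The same holds for sinks.

Since $M$ is planar, a closed transverse loop in $M$ meets each leaf finitely many times: its winding number is a bounded function which jumps in the same direction at every crossing. Likewise a simple transverse loop meets each leaf at most once, and meets no closed leaf.

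The next statement is \cite[Proposition 2]{LT18} applied to the trajectory of a recurrent point. Alternative (i) expresses that this trajectory has a transverse self-intersection.

\begin{theorem}[Le Calvez--Tal]\label{t:LT}
Let $w\in M$ be recurrent for $g$ and $g^{-1}$, and let $\til w\in P$ be a lift. Then one of the following holds.
\begin{itemize}
\item[(i)] For some $N\geq1$ and some deck transformation $S_0$, the pair $\bigl(R(h^{-N}\til w),L(h^N\til w)\bigr)$ is linked with its image by $S_0$.
\item[(ii)] There is a simple transverse loop $\Gamma\subset M$, with a lift $\til\Gamma$, such that the orbit of $\til w$ lies in the union of the leaves meeting $\til\Gamma$.
\end{itemize}
\end{theorem}

For a source $A$ and a sink $B$, write $A\too{n}B$ if $h^n(A)\cap B\ne\emptyset$. This relation persists when $n$, $A$ or $B$ is enlarged. We recall the forcing lemma \cite[Proposition 20]{LT18}, with its proof.

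\begin{lemma}\label{l:force}
If $A\too{n}B$ and $A'\too{n'}B'$, and $(A,B)$ is linked with $(A',B')$, then $A\too{n+n'}B'$.
\end{lemma}
\begin{proof}
The closed connected sets $h^n(A)\cup B$ and $A'\cup h^{-n'}(B')$ contain $A\cup B$ and $A'\cup B'$ respectively, so they meet. The intersections $h^n(A)\cap A'$, $B\cap A'$ and $B\cap h^{-n'}(B')$ are empty. Hence $h^n(A)$ meets $h^{-n'}(B')$.
\end{proof}

\section{Forcing horseshoes in a continuum}\label{s:combs}

A \emph{comb} consists of a deck transformation $S$ with $\kappa=\kappa(S)>0$, and of pairwise disjoint sources $A_k=S^kA_0$ and sinks $B_k=S^kB_0$ arranged as in \eqref{e:order}, such that $A_0\too{n}B_m$ for some $n,m\ge1$. Its \emph{speed} is $\kappa m/n$. We first show that combs produce shadowing, and then give two ways of finding them. In this section and the next, $\Delta_n$ means $\Delta_n^G$.

\subsection{Bridges}\label{s:bridges}
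Fix a comb. For every $j\geq 1$ we have $A_0\too{jn}B_l$ whenever $m\le l\le jm$. Indeed, for such $l$ and $1\le k\le m$, the pair $(A_0,B_m)$ is linked with $(A_k,B_{k+l})$, so Lemma \ref{l:force} gives the induction step.

Fix a large $j$ and put $N=jn$. For $m+1\le l\le jm$, the half-plane $h^{-N}(B_l)$ meets both $A_0$ and $A_1$. It contains neither, since it is disjoint from $h^{-N}(A_i)\subset A_i$. So the line $h^{-N}(\bd B_l)$ contains an arc $\delta_l$ crossing the closed strip $V=P\sm\inter(A_0\cup A_1)$ from $\bd A_0$ to $\bd A_1$. These arcs are pairwise disjoint and avoid all the $B_i$. Let $D_l\subset V$ be the compact disk between $\delta_l$ and $\delta_{l+1}$.

A \emph{$k$-bridge} is a continuum which avoids all the $A_i$ and meets $B_k$ and some $B_{k'}$ with $k'>k$. Bridges exist for every $k$, because the complement of a locally finite family of disjoint half-planes is connected.

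\begin{lemma}\label{l:bridge}
Let $(k_t)_{t\ge0}$ be integers with $m+1\le k_{t+1}-k_t\le jm-1$. Every $k_0$-bridge contains a point $x$ such that
\[
h^{tN}(x)\in S^{k_t}(D_{k_{t+1}-k_t})\sm\bigcup_iA_i\qquad\text{for all }t\ge0.
\]
\end{lemma}
\begin{proof}
Let $E$ be a $0$-bridge, meeting $B_0$ and $B_{k'}$. Since $(B_0,B_{k'})$ is linked with $(A_0,A_1)$, the set $E\cup B_0\cup B_{k'}$ meets $A_0\cup\delta_l\cup A_1$. Thus $E$ meets every $\delta_l$. As $E\subset V$, it has a subcontinuum $E'\subset D_l$ meeting $\delta_l$ and $\delta_{l+1}$. Then $h^N(E')$ meets $B_l$ and $B_{l+1}$ and avoids all the $A_i$, so it is an $l$-bridge. Iterating this and its $S$-translates gives a nested sequence of continua, and any point of their intersection will do.
\end{proof}

\begin{proposition}\label{p:shadow}
If there is a comb of speed $s$, every nondegenerate compact subinterval of $(0,s)$ is shadowed in $K$ for $G$.
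\end{proposition}
\begin{proof}
Let $J_j=[\kappa(m+1)/N,\kappa(jm-1)/N]$. Given a sequence $(x_i)$ with increments in $J_j$, apply Lemma \ref{l:bridge} to $k_t=\lfloor x_{tN}/\kappa\rfloor$. Then $G^{tN}(\varpi x)\in T^{\kappa k_t}\varpi(\bigcup_lD_l)$ for all $t$, so $J_j$ is shadowed in $\A$. As $j\to\infty$ these intervals exhaust $(0,s)$, and Lemma \ref{l:local}(2) applies.
\end{proof}

\subsection{Returns to a self-intersection}

\begin{lemma}\label{l:return}
Suppose that $w$ satisfies (i) in Theorem \ref{t:LT}. There are an open neighborhood $W$ of $w$ and $D>0$ such that, if $y\in W\cap g^{-n}(W)$ with $n\ge D$ and $\Delta_n(y)>D$, then there is a comb of speed at least
\[
\frac{\Delta_n(y)-D}{n+D}.
\]
In particular, if $w$ has rotation number $s>0$ for $G$, then for every $s'<s$ there is a comb of speed greater than $s'$.
\end{lemma}
\begin{proof}
Put $A=R(h^{-N}\til w)$, $B=L(h^N\til w)$ and $(A',B')=(S_0^{-1}A,S_0^{-1}B)$. Up to reversal, the cyclic order is $A',A,B',B$. Choose an open neighborhood $\til W$ of $\til w$, whose $\varpi$-image has diameter less than $1$, such that
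\[
h^{-N-1}x\prec h^{-N}\til w\quad\text{and}\quad h^N\til w\prec h^{N+1}x\qquad(x\in\til W).
\]
Let $W$ be its projection to $M$, and $D=2N+3+|\kappa(S_0)|$.

Lift $y$ to $x\in\til W$, and let $S_1$ be a deck transformation with $h^nx\in S_1\til W$. Then $|\kappa(S_1)-\Delta_n(y)|\le1$ and $A\too{n+2N+2}S_1B$. Moreover
\[
h^N\til w\prec h^{N+1}x\prec h^{n-N-1}x\prec S_1h^{-N}\til w,
\]
so $L(S_1h^{-N}\til w)\subset B$.

Put $S=S_1S_0$ and $\phi=\bd A'$. Then $R(\phi)=A'$ and $L(S\phi)=L(S_1h^{-N}\til w)\subset B$. Hence $\phi$ is an axis for $S$, the half-planes $A$ and $B'$ lie strictly between $\phi$ and $S\phi$, and up to reversal the cyclic order is $R(\phi),A,B',L(S\phi)$. So $A$ and $B'$ are lateral, on the same side, with pairwise disjoint translates, and $A<B'<SA$. Since $S_1B=SB'$, we have a comb with $m=1$, of speed $\kappa(S)/(n+2N+2)$. Finally $\kappa(S)\ge\Delta_n(y)-D$.

The last assertion follows by taking $y=w$ and large return times.
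\end{proof}

\subsection{Simple loops}\label{s:loops}
Call $y\in\inter\A\sm\Sigma$ \emph{reversing} if, for a lift $\til y$, there are $x\in P$, $n\geq1$ and a deck transformation $S_1$ such that
\[
\til y\prec x\prec S_1x\prec h^n\til y\quad\text{and}\quad\kappa(S_1)<0.
\]
Reversing points form an open set. A recurrent point $y$ with negative rotation number for $G$ is reversing: take $x=h\til y$ and use a large time at which the orbit returns close to $y$.

Suppose now that $w$ satisfies (ii) in Theorem \ref{t:LT} and has positive rotation number for $G$. Parametrize $\til\Gamma$ so that $\til\Gamma(t+1)=S\til\Gamma(t)$, where $S$ corresponds to one turn around $\Gamma$, and let $\phi_t$ be the leaf through $\til\Gamma(t)$. Let $\til U=\bigcup_t\phi_t$, let $U\subset M$ be its projection, and define $\tau\colon\til U\to\R$ by $\tau=t$ on $\phi_t$. We have the following properties.
\begin{itemize}
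\item $\til U$ is \emph{convex}: if $x\prec y\prec z$ with $x,z\in\til U$, then $y\in\til U$, because the leaf of $y$ separates $x$ from $z$.
\item $\til U$ is disjoint from its images by deck transformations other than the powers of $S$, because $\Gamma$ meets a leaf at most once and meets no closed leaf.
\item $\kappa(S)=1$ and $\tau(h^n\til w)\to\infty$. Indeed $|\kappa(S)|\le1$ as $\Gamma$ is simple, the function $\pr_1\circ\varpi-\kappa(S)\tau$ descends to a continuous function on $U$, the function $\tau$ increases along orbits, and $w$ is recurrent with positive rotation number.
\end{itemize}
It follows that no lift of a reversing point has its forward orbit in $\til U$. Otherwise $x$ and $S_1x$ would lie in $\til U$, and $S_1$ would be a positive power of $S$. Thus the forward trajectory of a reversing point is not contained in $U$. In particular:
\begin{equation}\label{e:rev}
\parbox{0.85\textwidth}{a reversing point of $M$ which is recurrent for $g$ and $g^{-1}$ and has positive rotation number for $G$ satisfies (i) in Theorem \ref{t:LT}.}
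\end{equation}

A \emph{cap} is a half-plane disjoint from $\til U$ and bounded by a leaf contained in $\bd\til U$. Distinct caps are disjoint. An \emph{excursion} of a transverse path in $M$ is a subpath with interior in $U$ and both endpoints outside $U$. We lift excursions so that their interior lies in $\til U$. The lift starts on a cap $A$ which is a source, and ends on a cap $B$ which is a sink. Along it, $\tau$ ranges over an interval $(a,b)$.

All the excursions we use will be subpaths of closed transverse loops. They meet the projection of $\phi_0$ finitely many times, so $a$ and $b$ are finite. We then have $A\subset\inter L(\phi_t)$ for $t<a$ and $A\subset\inter R(\phi_t)$ for $t>a$, and we say that $A$ has \emph{position} $a$. Similarly $B$ has position $b$. So both are lateral for the axis $\phi_0$, and their sides are their sides relative to the line $\til\Gamma$. Translating by $S$ adds $1$ to positions, and on each side a smaller position means a smaller cap in the linear order.

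An excursion is a \emph{visit} if $A$ and $B$ are on the same side, and a \emph{crossing} otherwise. Since $\Gamma$ separates $\A$, and a path meets $\Gamma$ only while it is in $U$, consecutive crossings of a path have opposite directions.

\begin{lemma}\label{l:caps}
Let a source $A$ and a sink $B$ be caps on the same side, with finite positions $a$ and $b\geq a+2$. If $A\too{n}B$, there is a comb of speed at least $(b-a-1)/n$.
\end{lemma}
\begin{proof}
The translates of $A$ and $B$ are distinct caps, hence disjoint. Write $B=S^mB_0$ with $B_0$ as in \eqref{e:order}. The position of $B_0$ is at most $a+1$, so $m\ge b-a-1$.
\end{proof}

\section{Handel's theorem without exceptional values}

\begin{proof}[Proof of Theorem \ref{B}]
Attaching collars to $\A$, we may assume that $K\subset\inter\A$. If $K$ does not separate the boundary circles, the components of $\pi^{-1}(K)$ are compact and are permuted by $F$. Then $\orho(F,K)$ is a single integer and there is nothing to prove. So we assume that $K$ separates them.

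Consider the chain transitive subsets of $Y$ whose rotation interval contains $\alpha$. The intersection of a totally ordered family of them is a Hausdorff limit of members of the family, so it is again one of them. By Zorn's lemma we may assume that $Y$ has no proper subset of this kind. Consequently:
\begin{equation}\label{e:min}
\text{if $\nu_k$ are ergodic measures on $Y$ and $\rho(F,\nu_k)\to\alpha$, then $\supp\nu_k\to Y$.}
\end{equation}
In particular, an ergodic measure on $Y$ with rotation number $\alpha$ has support $Y$.

Write $\orho(F,Y)=[\beta_-,\beta_+]$. We may assume that $\beta_-<\beta_+$, since otherwise $Y$ realizes $\alpha$. Up to conjugating by $(x,y)\mapsto(-x,y)$, one of the following holds.
\begin{enumerate}
\item[(I)] $\alpha=\beta_+$.
\item[(II)] $\alpha>\beta_-$, and there are ergodic measures $\nu_k$ on $Y$ with $\rho(F,\nu_k)>\alpha$ and $\rho(F,\nu_k)\to\alpha$.
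\item[(III)] $\beta_-<\alpha<\beta_+$, and there is $\epsilon>0$ such that every ergodic measure $\nu$ on $Y$ satisfies $\rho(F,\nu)=\alpha$ or $|\rho(F,\nu)-\alpha|\ge\epsilon$.
\end{enumerate}
Choose a regular rational $r=p/q\in(\beta_-,\alpha)$, with $\alpha-r<\epsilon/3$ in case (III). Take $g$ and $G$ as in Section \ref{s:setup}, and put $\sigma=q(\alpha-r)>0$. By Proposition \ref{p:shadow}, it suffices to find a comb of speed greater than $\sigma$.

Let $\nu$ be an $f$-ergodic measure on $K$. Almost every point $w$ is \emph{typical} in the following sense. It is recurrent for $g$ and $g^{-1}$, and its $g$-orbit is equidistributed for a $g$-ergodic measure $\nu_w$ with $w\in\supp\nu_w$ and $\nu=\frac1q\sum_{j=0}^{q-1}f^j_*\nu_w$. Its rotation number for $G$ is $q(\rho(F,\nu)-r)$. Fix a typical point $w_-$ for an ergodic measure on $Y$ with rotation number $\beta_-$. All the points $f^j(w_-)$ are reversing.

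\smallskip
\noindent\textbf{Case (II).} By \eqref{e:min}, for large $k$ the measure $\nu_k$ has a typical point close enough to $w_-$ to be reversing. Its rotation number for $G$ exceeds $\sigma$, so \eqref{e:rev} and Lemma \ref{l:return} give the required comb.

\smallskip
\noindent\textbf{Case (I).} There is an ergodic measure on $Y$ with rotation number $\alpha$. Its support is $Y$, so it has a reversing typical point $w$. By \eqref{e:rev} we may take $W$ and $D$ as in Lemma \ref{l:return}. Let $Y_0=\supp\nu_w$. This is the closure of the $g$-orbit of $w$, and $Y=\bigcup_jf^j(Y_0)$.

\begin{claim}\label{c:avoid}
Every $g$-invariant probability on $Y_0\sm W$ has rotation number less than $\sigma$ for $G$.
\end{claim}
\begin{proof}
Since $\alpha=\beta_+$, no such rotation number exceeds $\sigma$. If the claim fails, there is a $g$-ergodic measure $\nu'$ on $Y_0\sm W$ with rotation number $\sigma$. Its average under $f$ is $f$-ergodic with rotation number $\alpha$, so it has support $Y$. Hence $w\in f^j(\supp\nu')$ for some $j\geq0$, and
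\[
Y_0\subset f^j(\supp\nu')\subset f^j(Y_0).
\]
As $f^{qj}(Y_0)=Y_0$, these inclusions are equalities. So $w\in Y_0=\supp\nu'$, a contradiction.
\end{proof}

Suppose that there is no comb of speed greater than $\sigma$. By Lemma \ref{l:return}, the quantity $\Delta_n-n\sigma$ is bounded above on the $g$-orbit segments in $Y_0$ which start and end in $W$. By Claim \ref{c:avoid} and a limit of empirical measures, it is also bounded above on the segments in $Y_0\sm W$. Cutting an arbitrary segment at its first and last visits to $W$, we find $C>0$ with
\[
\Delta_n(y)-n\sigma\le C\qquad(y\in Y_0,\ n\ge0).
\]
We finish with the subordination argument of ergodic optimization (cf.\ \cite{B}). The set $Y_0$ contains some $f^j(w_-)$, so for some $k$ the open set $\{\Delta_k-k\sigma<-C-1\}$ meets $Y_0$. The orbit of $w$ visits this set with positive frequency. Thus there is $\eta>0$ such that, for large $n$, the time interval $[0,n]$ contains at least $\eta n$ disjoint blocks of length $k$ each contributing less than $-C-1$. Each gap between blocks contributes at most $C$, so $\Delta_n(w)-n\sigma\le C-\eta n$. This is impossible, since $w$ has rotation number $\sigma$.

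\smallskip
\noindent\textbf{Case (III).} Put $c=4\sigma$, so that $c<q(\alpha+\epsilon-r)$. No ergodic measure on $Y$ has rotation number $r$, so $Y\cap\Sigma=\emptyset$. Let $w\in Y$ be typical for an ergodic measure with rotation number $\beta_+$. If $w$ satisfies (i) in Theorem \ref{t:LT}, we conclude by Lemma \ref{l:return}. So we assume (ii) and use the notation of Section \ref{s:loops}. The set $Y\cap M$ is compact, and open in $Y$. Let $\til Y\subset P$ be its preimage.

\begin{claim}\label{c:speed}
There is $C>0$ such that $\tau(h^nx)-\tau(x)\ge cn-C$ whenever $n\geq0$, $x\in\til Y$ and $x,h^nx\in\til U$.
\end{claim}
\begin{proof}
Let $x_k\in\til Y$ satisfy $h^{\pm1}x_k\in\til U$, and suppose that their projections converge to $y$. Choose a lift $\til y$ and deck transformations $S_k$ with $S_kx_k\to\til y$. For large $k$ we have $S_kh^{-1}x_k\prec\til y\prec S_khx_k$, so $\til y\in S_k\til U$ by convexity. Hence $y\in U$, and if we choose $\til y\in\til U$, the $S_k$ are eventually powers of $S$. This has two consequences. First, $\tau-\pr_1\circ\varpi$ is bounded on $\{x\in\til Y:h^{\pm1}x\in\til U\}$. Second, if $h^{\pm n_k}x_k\in\til U$ with $n_k\to\infty$, the same convexity argument shows that the whole orbit of $\til y$ lies in $\til U$, so $y$ is not reversing.

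Suppose the claim fails. Then there are orbit segments in $\til Y\cap\til U$, of lengths $n_k\to\infty$, along which $\tau$ increases by less than $cn_k$. A limit of their projected empirical measures is a $g$-invariant measure on $Y$. By the first consequence its rotation number for $G$ is at most $c$, and by the second its support contains no reversing point. Some ergodic component $\nu'$ has both properties.

Recurrent points with negative rotation number are reversing, so $\rho(G,\nu')\ge0$. The average of $\nu'$ under $f$ is therefore an ergodic measure with rotation number in $[r,\alpha+\epsilon)$ for $F$. By (III) this number is $\alpha$, so that measure has support $Y$. Then $\supp\nu'$ contains one of the reversing points $f^j(w_-)$, a contradiction.
\end{proof}

Fix a large $n$ and put $\ell=c(n-1)-C-3$. If $\eta>0$ is small, every $\eta$-chain for $g$ in $Y$ through $w$ stays in $M$ and lifts to a chain $(x_i)$ for $h$ in $\til Y$. By compactness of $Y\cap M$, we may also assume that
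\begin{equation}\label{e:chain}
h^{j-1}x_i\prec x_{i+j}\prec h^{j+1}x_i\qquad(1\le j\le n+1).
\end{equation}
There is a periodic $\eta$-chain for $g$ in $Y$ which contains $w,g(w),\dots,g^n(w)$ and an arbitrarily long initial piece of the $g$-orbit of some $f^j(w_-)$. To obtain it, take a fine periodic chain for $f$ in $Y$ containing long pieces of the orbits of $w$ and $w_-$, go around it $q$ times, and keep every $q$-th point.

By \eqref{e:chain}, consecutive points of this chain are joined by transverse paths, which form a closed transverse loop. As $f^j(w_-)$ is reversing, the loop is not contained in $U$. Call an excursion of the loop \emph{long} if its interior contains at least $n+1$ points of the chain. The piece of the orbit of $w$ lies in a long excursion $e$.

\begin{claim}\label{c:long}
If a long excursion goes from a cap $A$ of position $a$ to a cap $B$ of position $b$, then $A\too{n+2}L(\phi_{a+\ell})$ and $R(\phi_{b-\ell})\too{n+2}B$.
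\end{claim}
\begin{proof}
Let $x_1,\dots,x_j$ be the chain points in its interior, so that $x_0\in A$ and $x_{j+1}\in B$. By \eqref{e:chain} and convexity, $h^{n-1}x_1\in\til U$. Claim \ref{c:speed} then gives
\[
\tau(x_{n+1})\ge\tau(h^{n-1}x_1)\ge\tau(x_1)+c(n-1)-C\ge a+\ell.
\]
Since $x_{n+1}\prec h^{n+2}x_0$, the first relation follows. In the same way $\tau(x_{j-n})\le\tau(x_j)-\ell\le b-\ell$, and $x_{j+1}\prec h^{n+2}x_{j-n}$ gives the second.
\end{proof}

Let $B$ be the final cap of $e$, with position $b$. Put $e'=e$ if $e$ is a visit, and otherwise let $e'$ be the next crossing along the loop. Let $A'$ and $B'$ be the caps of $e'$, with positions $a'$ and $b'$. In both cases $A'$ is on the same side as $B$.

\begin{claim}\label{c:entry}
$A'\too{2n+2}L(\phi_{a'+\ell})$.
\end{claim}
\begin{proof}
If $e'$ is long, use Claim \ref{c:long}. Otherwise $e'$ is a crossing, and $A'\too{n+2}B'$ by \eqref{e:chain}. If $b'>a'+\ell$, then $B'\subset L(\phi_{a'+\ell})$ and we are done. If not, $(A',B')$ is linked with $\bigl(R(\phi_{a'-1}),L(\phi_{a'+\ell+1})\bigr)$. Applying Claim \ref{c:speed} to the $S$-translate of $\til w$ on which $\tau\in(a'-2,a'-1]$, we get $R(\phi_{a'-1})\too{n}L(\phi_{a'+\ell+1})$. Now use Lemma \ref{l:force}.
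\end{proof}

Translate the lift of $e$ by a power of $S$, keeping $A'$ fixed, so that $a'+\ell-1\le b<a'+\ell$. Then $b-\ell<a'<b<a'+\ell$, so $\bigl(A',L(\phi_{a'+\ell})\bigr)$ is linked with $\bigl(R(\phi_{b-\ell}),B\bigr)$. Claims \ref{c:long} and \ref{c:entry} and Lemma \ref{l:force} give $A'\too{3n+4}B$. By Lemma \ref{l:caps} there is a comb of speed at least $(\ell-2)/(3n+4)$. Since $C$ does not depend on $n$, this tends to $c/3>\sigma$ as $n\to\infty$. The theorem is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $z_k\in K$ have rotation numbers $\alpha_k\to\alpha$. A subsequence of the sets $\omega(z_k)$ converges to a chain transitive set $Y\subset K$ with $\alpha\in\orho(F,Y)$. In either alternative of Theorem \ref{B}, the number $\alpha$ is realized by a compact invariant subset of $K$, and hence by any minimal subset of it. In particular $\alpha\in\rho(F,K)$.
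\end{proof}

\section{Shadowing and entropy on circloids}

Let $K$ be an invariant circloid whose rotation set is not a point. Put $X=\bd K$ and $\cX=\pi^{-1}(X)$. By \cite[Corollary C]{K}, the set $\rho(F,K)$ is an interval and each of its elements is the rotation number of an ergodic measure on $K$. The components of $\inter K$ are complementary disks of $X$, so every irrational element is the rotation number of a point of $X$.

We apply Sections \ref{s:setup}--\ref{s:combs} to the continuum $X$. A \emph{comb for $(F,r)$} means a comb for a choice of $g$ and of the foliation associated with the regular rational $r$. The first lemma is a localized form of the argument behind \cite[Theorem A]{LT22}.

\begin{lemma}\label{l:omega}
If $z\in X$ and the regular rational $r$ is interior to $\orho(F,\omega(z))$, then there is a comb for $(F,r)$.
\end{lemma}
\begin{proof}
Take typical points $w$ and $w_-$ of ergodic measures on $\omega(z)$ with rotation numbers greater and smaller than $r$, respectively. Replacing them by $f$-iterates, we may assume that the forward $g$-orbit of $z$ accumulates on both. By Lemma \ref{l:return} we may assume that $w$ satisfies (ii) in Theorem \ref{t:LT}.

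The forward trajectory of $z$ leaves $U$ infinitely often, since $w_-$ is reversing. It also passes arbitrarily close to $w$, so it has infinitely many excursions with $b-a\ge4$. All late excursions are subpaths of closed transverse loops, because a point near $w$ can be joined to a point near $g(w)$ by a transverse path. Since we are following an orbit, the caps of every excursion satisfy $A\too{n}B$ for some $n$.

If a late excursion with $b-a\geq4$ is a visit, apply Lemma \ref{l:caps}. Otherwise take a late crossing from $A$ to $B$ with $b-a\ge4$. Let the next crossing go from $A'$ to $B'$, with positions $a'<b'$, and translate it so that $a<a'\le a+1$. Then $A<B'$ on one side and $A'<B$ on the other, so $(A',B')$ is linked with $(A,B)$. By Lemma \ref{l:force}, $A'\too{n}B$ for some $n$, and Lemma \ref{l:caps} applies.
\end{proof}

\begin{lemma}\label{l:dense}
Every nondegenerate compact interval $I\subset\rho(F,K)$ contains a rational $r$ such that there is a comb for $(F,r)$ or for $(F^{-1},-r)$.
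\end{lemma}
\begin{proof}
Suppose not, and let $\chi\colon\R\to I$ be the nearest point retraction. By Lemma \ref{l:omega}, applied to $f$ and $f^{-1}$, the rotation interval of the $\omega$- or $\alpha$-limit set of a point of $X$ meets $I$ in at most one point. So $\chi(\Delta_n^F(z)/n)$ converges as $n\to+\infty$, and also as $n\to-\infty$, for every $z\in X$.

Put $\delta=|I|/20$. By Baire's theorem there are nonempty relatively open sets $O^\pm\subset X$, numbers $v^\pm\in I$ and $n_0$ such that
\[
|\chi(\Delta_n^F(z)/n)-v^\pm|\le\delta\qquad(z\in O^\pm,\ \pm n\ge n_0).
\]
Take $L$ from Lemma \ref{l:long}(1), valid for both $O^+$ and $O^-$. Choose $w\in X$ with rotation number $s\in I$ such that $|s-v^+|\ge|I|/3$. By Lemma \ref{l:long} there is a continuum $E\subset\cX$ containing a lift of $w$ and a lift of a point of $O^+$.

Let $I'\subset I$ be the open interval of length $|I|/4$ going from $s$ towards $v^+$. For $v\in I'$ and large $n$, the projection $\pr_1F^n(E)$ contains $[nv,nv+L]$. So $F^n(E)$ contains a lift of a point $z_n\in O^-$ with first coordinate in $[nv,nv+L]$. Since $E$ is bounded, $\Delta^F_{-n}(z_n)/(-n)\to v$. Hence $|v-v^-|\le\delta$ for all $v\in I'$, which is impossible as $|I'|>2\delta$.
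\end{proof}

Call $z\in\cX$ a \emph{forward $(s,C)$-point} if $|\pr_1(F^n(z)-z)-ns|\le C$ for all $n\ge0$. Call it a \emph{backward $(s,C)$-point} if this holds for all $n\le0$. The next lemma says, roughly, that a long continuum passing through the middle of a horseshoe must cross it either horizontally or vertically.

\begin{lemma}\label{l:ring}
Suppose there is a comb for $(F,r)$. Then there are $s$ arbitrarily close to $r$, and constants $C,L$ depending on $s$, such that every subcontinuum of $\cX$ of width at least $L$ contains a forward or a backward $(s,C)$-point.
\end{lemma}
\begin{proof}
We use the notation of Section \ref{s:bridges}, with $j$ so large that $jm\ge m+11$ and $\kappa(m+11)/N<\theta_0$. Order the arcs $\delta_l$ as they occur along the strip $V$. Let $\cR\subset V$ be the compact disk between the first and the last. Let $O$ be the open disk in $\inter V$ between the second and the next to last.

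The disk $\cR$ avoids all the $B_i$, because these are connected, unbounded and disjoint from $\bd\cR$. By local finiteness there is $i_0$ such that $\cR$ meets $A_i$ only if $|i|\le i_0$. Each of the four outer arcs is a side of at most two of the disks $D_l$. So there are $l_1<l_2$ in $[m+1,m+10]$ such that $D_{l_1}$ and $D_{l_2}$ are contained in $O\cup A_0\cup A_1$. Put $s=r+\kappa l_1/(qN)$, which tends to $r$ as $j\to\infty$.

Apply Lemma \ref{l:bridge} with constant increments $l_1$, both to the comb and to its time reversal. In the latter $h$ and $S$ are inverted and the $A_i$ and $B_i$ exchange roles. We get a constant $C_0$ such that, for any continuum $E'\subset\varpi^{-1}(\cX)$:
\begin{itemize}
\item[(a)] if $E'$ avoids all the $A_i$ and meets two of the $B_i$, then $\varpi(E')$ contains a forward $(s,C_0)$-point;
\item[(b)] if $E'$ avoids all the $B_i$ and meets two of the $A_i$, then $\varpi(E')$ contains a backward $(s,C_0)$-point.
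\end{itemize}

We next find a point over $X$ whose orbit stays in translates of $O$. Fix an irrational $\lambda\in(l_1,l_2)$. Consider the sequences $(k_t)_{t\in\Z}$ with $k_0=0$, with increments in $\{l_1,l_2\}$, and with $|k_t-k_{t'}-(t-t')\lambda|\le l_2-l_1$ for all $t,t'$. They form a nonempty compact set. Let $\Lambda$ be the set of $x\in P$ such that, for one of these sequences,
\[
h^{tN}x\in S^{k_t}(D_{k_{t+1}-k_t})\sm\bigcup_i\inter A_i\qquad(t\in\Z).
\]
This set is compact, and it is nonempty by Lemma \ref{l:bridge} and a limit argument. Its projection to $\A$ is $g^N$-invariant, with rotation number $\kappa\lambda/N\in(0,\theta_0)$ for $G$. By Lemma \ref{l:local}(1) there is $x\in\Lambda$ with $\varpi x\in\cX$. Since $h^{-N}(A_i)\subset\inter A_i$, the points $h^{tN}x$ avoid all the $A_i$. So $h^{tN}x\in S^{k_t}O$ for all $t$.

Fix $t>0$ with $k_t>2i_0$. The set $O\cap h^{-tN}(S^{k_t}O)$ is an open neighborhood of $x$. Let $E\subset\cX$ be a continuum of width at least $L$. If $L$ is large enough, then by Lemma \ref{l:long}(1) we may translate $E$ so that it contains $\varpi x'$ for some $x'$ in this neighborhood. We also take $L$ so large that both $E$ and $G^{tN}(E)$ are wider than $\varpi(\cR)$.

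For $u\in\{0,t\}$, let $E_u$ be the component of $h^{uN}x'$ in the compact set
\[
S^{k_u}(\cR)\cap\varpi^{-1}(G^{uN}E).
\]
It meets $\bd(S^{k_u}\cR)$. Otherwise it would lie in a compact, relatively open subset of $\varpi^{-1}(G^{uN}E)$ contained in $S^{k_u}(\cR)$. Since $\varpi$ is an open map, the image of that subset would be all of $G^{uN}E$, which is too wide.

Suppose that one of the $E_u$ avoids all the $A_i$. Then it joins $S^{k_u}O$ to the translate of the first or the last arc, so it meets two of the arcs $S^{k_u}\delta_l$. Thus (a) applies to $h^N(E_u)$. Pulling back by $G^{(u+1)N}$, we find a forward $(s,C)$-point in $E$, with $C$ independent of $E$.

Otherwise $E_0$ meets some $A_i$ with $|i|\le i_0$, and $E_t$ meets some $A_{i'}$ with $|i'-k_t|\le i_0$. Then $i\ne i'$. Both sets avoid all the $B_k$. Since sources are backward invariant and sinks are forward invariant, the set $E_0\cup h^{-tN}(E_t)$ meets $A_i$ and $A_{i'}$ and avoids all the $B_k$. It is a continuum, as both parts contain $x'$, and $\varpi$ maps it into $E$. So (b) applies.
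\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Let $J$ be a nondegenerate compact interval in the interior of $\rho(F,K)$. The conclusion of Lemma \ref{l:ring} is symmetric under time reversal. So Lemmas \ref{l:dense} and \ref{l:ring} give three distinct numbers $s_0,s_1,s_2$, with $s_1<\min J$ and $s_2>\max J$, and constants $C,L$ with the following property. Every subcontinuum of $\cX$ of width at least $L$ contains, for each $i$, a forward or a backward $(s_i,C)$-point.

Call a subcontinuum of $\cX$ \emph{good} if it has width $L$ and contains both a forward $(s_1,C)$-point and a forward $(s_2,C)$-point. We first show that we may assume that good continua exist. Take any continuum $E_*\subset\cX$ of width $L$. Two of the three numbers occur in $E_*$ with the same time direction. Replacing $f$ by $f^{-1}$ and all speeds by their opposites if necessary, which does not affect the statement, we assume that this direction is forward. Choose $v\notin\{s_1,s_2\}$ strictly between these two numbers. For large $n$, the set $F^n(E_*)$ has a subcontinuum projecting onto $[nv,nv+L]$. Its image by $F^{-n}$ lies in $E_*$, so for large $n$ it has no backward $(s_1,C)$- or $(s_2,C)$-point. Hence it is good.

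Choose $N$ such that $N\operatorname{dist}(s_i,J)>C+L$ for $i=1,2$. Let $E$ be good, with $\pr_1E=[u,u+L]$, and let $u'\in u+NJ$. The two forward points of $E$ show that $\pr_1F^N(E)\supset[u',u'+L]$. Take a subcontinuum $E'\subset F^N(E)$ projecting onto $[u',u'+L]$. For $z\in E'$, the number $\pr_1(z-F^{-N}z)$ is within $L$ of $NJ$. So $z$ is not a backward $(s_1,C)$- or $(s_2,C)$-point, and $E'$ is good.

Finally, let $(x_i)_{i\geq0}$ have increments in $J$. Translating by $T$, choose a good $E_0$ with $\pr_1E_0=[u_0,u_0+L]$ and $|u_0-x_0|\le1$. Inductively we obtain good continua $E_{t+1}\subset F^N(E_t)$ with $\min\pr_1E_t=u_0+x_{tN}-x_0$. Any point of $\bigcap_tF^{-tN}(E_t)$ follows $(x_i)$ within $L+1$ at the times $tN$. It therefore follows it at all times, within a constant independent of the sequence.
\end{proof}

\begin{proof}[Proof of Corollary \ref{D}]
By Theorem \ref{C}, some interval $[a,b]$ is shadowed in $X$, with a constant $C$. Choose $N$ with $N(b-a)\geq4C+1$. There are $2^k$ sequences whose increments are constantly $a$ or constantly $b$ on each of $k$ consecutive blocks of length $N$. Choose a shadowing point for each. For two different sequences, the values of $\Delta_N^F$ along the two orbits differ by at least $1$ at the beginning of some block. Since $\Delta_N^F$ is uniformly continuous, the projections of the $2^k$ points are $(kN,\delta)$-separated, for some $\delta>0$ independent of $k$. Hence $h_{\mathrm{top}}(f|_X)\ge(\log2)/N$.
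\end{proof}

\end{document}
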